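\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{ob}{Observation}
\newcommand{\E}{\mathbb{E}}
\newcommand{\last}{\operatorname{last}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}

\title{The Complexity of Dynamic Fractional Cascading\\ on Every Catalog Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dynamic fractional cascading, every vertex of a bounded-degree graph $G$ carries a changing list of keys, and a query asks for the predecessor of one key in all lists of a connected set of $k$ vertices. Afshani proved that a pointer machine with polylogarithmic update time and query time $O(\log n+\alpha k)$ must have $\alpha=\Omega(\sqrt{\log\log n})$.

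We determine the optimal $\alpha$, up to a constant factor, for each individual graph $G$ and each update time $U$ above a fixed polylogarithm. Let $\tau=\log n/\log^2U$. Let $A\ge2$ be the least integer such that every connected set of at most $\log n$ vertices has at most $A\log n$ vertices within distance $\tau/A$. Then $\alpha=\Theta(\log A)$.

On the hardest graphs, which include binary trees and grids, this gives the trade-off $\alpha=\Theta(\log(2+\log n/\log^2U))$. Thus the classical factor $\log\log n$ is optimal even with update time $2^{\log^{0.49}n}$, and the static query time can be achieved exactly when $U=2^{\Omega(\sqrt{\log n})}$. The lower bound allows randomization, and it allows both updates and queries to be amortized.
\end{abstract}

\section{Introduction}

Many data structures search for the same key in a number of sorted lists. Chazelle and Guibas~\cite{CG} formulated this task as follows. A \emph{catalog graph} $G$ of bounded degree has a list of keys, called a \emph{catalog}, at each vertex. A query consists of a key $y$ and a connected set of $k$ vertices, and it asks for the predecessor of $y$ in each of the $k$ catalogs. Their technique, fractional cascading, answers it in $O(\log n+k)$ time, where $n$ bounds the number of keys and vertices.

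\subparagraph{The dynamic case.}
With insertions and deletions, the known query time is $O(\log n+k\log\log n)$. Mehlhorn and N\"aher~\cite{MN} obtained it with amortized update time $O(\log\log n)$ once the position of the update is known, and Dietz and Raman~\cite{DR} made the updates worst-case. Giora and Kaplan~\cite{GK} treated graphs of large degree. The extra factor disappears if there are only insertions and their cost is amortized~\cite{MN}, or if $G$ is a path (see~\cite{Afs}). On a word RAM, Nekrich~\cite{Nek} removed it for the easier problem of searching in the union of the catalogs on a path to the root of a tree.

\subparagraph{Pointer machine lower bounds.}
Mehlhorn, N\"aher and Alt~\cite{MNA} proved an $\Omega(\log\log n)$ bound for a single dynamic predecessor search. This does not prevent $k$ searches from sharing their work. The first lower bound for the whole problem, and to our knowledge the best published one, is due to Afshani~\cite{Afs}: with polylogarithmic update time, a query time of $O(\log n+\alpha k)$ requires $\alpha=\Omega(\sqrt{\log\log n})$. We call $\alpha$ the \emph{overhead}. His theorem leaves open the true overhead, its dependence on the update time, and its dependence on the graph.

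\subsection{Our Results}

One parameter answers all three questions. Logarithms are in base two.

\begin{definition}
Let $\tau=\log n/\log^2U$. The \emph{growth index} $A(G,n,U)$ is the least integer $A\ge2$ such that, for every connected set $K$ of at most $\log n$ vertices of $G$, at most $A\log n$ vertices lie within distance $\tau/A$ of $K$.
\end{definition}

The condition is trivial when $A>\tau$, so $A(G,n,U)\le\tau+2$.

\begin{theorem}\label{thm:main}
For every constant $\Delta\ge3$ there is a constant $c_0$ with the following property. Let $G$ have at most $n$ vertices and degree at most $\Delta$. Let $U\ge\log n$ and $A=A(G,n,U)$.
\begin{enumerate}
\item[(i)] For every $1\le k\le\log n$, a pointer machine structure for $G$ with update time $U$ needs time $\Omega(\log n+k\log A)$ for queries of at most $k$ vertices. This holds for fully dynamic structures with amortized bounds and for incremental structures with worst-case bounds, even if they are randomized.
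\item[(ii)] If $U\ge\log^{c_0}n$, there is a deterministic, fully dynamic pointer machine structure for $G$ with amortized update time $U$ and worst-case query time $O(\log n+k\log A)$ for all $k$.
\end{enumerate}
In particular, for $U\ge\log^{c_0}n$ the optimal overhead on $G$ is $\Theta(\log A)$.
\end{theorem}

\begin{corollary}\label{cor:trade}
For $U\ge\log^{c_0}n$, the optimal overhead over all graphs of degree at most $\Delta$ is
\[
\Theta\left(\log\left(2+\frac{\log n}{\log^2U}\right)\right).
\]
This overhead is needed on every complete binary tree and every square grid with at least $\log^2n$ vertices. It is also needed on some planar graph of degree three when all queries are paths of at most $\log n$ vertices.
\end{corollary}

For polylogarithmic $U$, this raises Afshani's bound to the optimal $\Omega(\log\log n)$. The same bound holds up to $U=2^{\log^{1/2-\varepsilon}n}$ for each fixed $\varepsilon>0$, while $U=2^{\varepsilon\sqrt{\log n}}$ already gives constant overhead on every graph.

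Other graphs are easier. If balls of radius $\rho$ have $O(\rho)$ vertices, then $A=O(1)$, and the static query time is possible with polylogarithmic updates. Intermediate overheads also occur. Take a path of at least $\log n$ vertices and hang a path of $g$ vertices from each of them. The growth index of this comb is $O(g)$ and $\Omega(\min\{g,\sqrt\tau\})$, so its optimal overhead is $\Theta(\log(2+\min\{g,\tau\}))$.

Theorem~\ref{thm:main} concerns arbitrary connected queries. Our hard queries in a binary tree are subtrees, whereas those of~\cite{Afs} are root-to-leaf paths. We make no claim about that restricted family, or about the rectangle stabbing bound derived from it in~\cite{Afs}.

\section{The Model of Computation}

For the lower bound we use the strengthened pointer machine of~\cite{Cha,Afs}. The memory is a directed graph of at most $n^{\log n}$ cells, one of which is the root. A cell has two pointers and holds at most one \emph{item}, that is, one key of one catalog. Every insertion creates a new item, which cannot be stored before it is inserted. The catalogs start empty and never hold more than $n$ items in total. The initial pointers are arbitrary, and computation and knowledge of the memory are free. An update pays for the cells it writes.

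A query starts at the root and must reach, by following pointers, a cell holding each answer. It may rewrite cells it has reached, or blank cells, using only the pointers and items it has seen. It pays for every cell reached or written. Consequently, a query or a run of consecutive queries costs at least the size of a smallest tree that starts at the root and contains all the answers, in the memory as it was beforehand. Giving the query pointers to its vertices would not affect our bounds, since a static copy of $G$ provides them in $O(\log n+k)$ time.

Randomized structures must always answer correctly, and their costs are measured in expectation. Amortized update time $U$ and query time $T$ mean that any sequence of $n_u$ updates and $n_q$ queries costs at most $n_uU+n_qT$. Worst-case bounds apply to each operation separately.

Our upper bound pays for all its computation. It compares keys, follows pointers, and uses additions, shifts and Boolean operations on $O(\log n)$-bit words, but it never computes an address. It receives the whole query at once. Its space and initialization time are $nU^{O(1)}$.

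\section{Preliminaries}

We use the following standard fact several times.

\begin{lemma}\label{lem:part}
For an integer $\rho\ge1$, a tree of degree at most $\Delta$ can be partitioned in linear time into subtrees of at most $\Delta\rho$ vertices. Unless there is only one part, each has at least $\rho$ vertices.
\end{lemma}
\begin{proof}
Root the tree at a leaf and repeatedly cut off a lowest subtree with at least $\rho$ vertices. Such a subtree has at most $1+(\Delta-1)(\rho-1)$ vertices. Add the fewer than $\rho$ remaining vertices to the last part.
\end{proof}

\subsection{The Selection Problem}

Every graph of large growth index contains the same hard problem. In the \emph{selection problem} there are $m$ \emph{stages}, each stage has $a$ \emph{options}, and each option has $r$ catalogs. The catalogs are thus indexed by $(s,x,\nu)\in[m]\times[a]\times[r]$. A query is a key $y$ and a function $Q:[m]\to[a]$. It asks for the predecessor of $y$ in the $mr$ \emph{queried catalogs} $(s,Q(s),\nu)$.

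\begin{proposition}\label{prop:sel}
There is an absolute constant $a_0$ such that the following holds. If $U\ge\log n$, $a\ge a_0$, $mr\le\log n$ and $a^2r\le\tau$, then the selection problem with update time $U$ requires query time $\Omega(mr\log a)$, in both settings of Theorem~\ref{thm:main}(i).
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
In any memory, most of the items of a catalog of size $\sqrt n$ are at distance $\Omega(\log n)$ from the root. Random queries therefore cost $\Omega(\log n)$ each. So we may assume that $A$ exceeds a large constant.

Let $r=\lfloor\tau/(A-1)\rfloor$. By the minimality of $A$, there is a connected set $K$ with $|K|\le\log n$ whose $r$-neighborhood has more than $(A-1)\log n$ vertices. In particular $r\ge1$. This neighborhood is connected. By Lemma~\ref{lem:part}, it splits into at least $(A-1)\log n/(\Delta r)$ connected parts, each with between $r$ and $\Delta r$ vertices. Put $m=\lfloor\log n/r\rfloor$ and $a=\lfloor\sqrt{A-1}\rfloor$. There are at least $ma$ parts, so each option can place its catalogs in a part of its own.

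Given $Q$, take $K$, the $m$ chosen parts, and a path of length at most $r$ from each of these parts to $K$. The union is connected and has $O(\log n)$ vertices. By Lemma~\ref{lem:part} it splits into $O(\log n/k)$ connected sets of size at most $k$. Hence query time $T$ on $G$ gives query time $O(T\log n/k)$ for selection. Since $a^2r\le\tau$ and $mr\ge\frac12\log n$, Proposition~\ref{prop:sel} yields $T=\Omega(k\log A)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trade}]
The upper bound follows from Theorem~\ref{thm:main}(ii) and $A\le\tau+2$. For the lower bounds we may assume that $\tau$ is large. Let $K$ consist of the first $\lfloor\log n\rfloor$ vertices of the tree in breadth-first order, or of $\lfloor\log n\rfloor$ consecutive vertices in a row of the grid. For integers $\rho\le\tau$, the $\rho$-neighborhood of $K$ has at least $\rho|K|$ vertices. Thus $A=\Omega(\sqrt\tau)$.

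For path queries, let $a=r=\lfloor\tau^{1/3}\rfloor$ and $m=\lfloor\log n/r\rfloor$. A stage consists of $a$ paths of $r$ vertices, which run between the leaves of two balanced binary trees. Join the stages in series at the roots of these trees. This graph is planar and has degree three. The catalogs of any selection query lie on a path of $O(\log n)$ vertices, which we cut into $O(1)$ queries. Now apply Proposition~\ref{prop:sel}.
\end{proof}

\subsection{The Structure of the Proof}

Sections~\ref{sec:input}--\ref{sec:lb} prove Proposition~\ref{prop:sel}. We insert equally spaced keys into catalogs at random times, with later insertions more widely spaced. We then cut the tree explored by a query into disjoint connectors and show that a connector of $z$ cells holds $O(z/\log a)$ answers. To do so, we give each connector a short description from which its growth can be replayed as the updates arrive. The replay must predict which cells are about to lead to answers, and each correct prediction costs a factor of about $1/a$ in probability.

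Several ingredients come from Afshani~\cite{Afs}. These are the insertion of grids in random epochs, connectors whose paths are not rewritten after their answers arrive, their division into large and small branches, and the observation that a cell serving a narrow range of queries can rarely be written much later. Geometrically shrinking epochs go back to Fredman and Saks~\cite{FS}, and the counting of small subtrees to Chazelle~\cite{Cha}.

There are three main differences from~\cite{Afs}. First, we name the root of a connector with a number of bits proportional to its size, instead of $\log n$ bits, so connectors of all sizes are useful. Second, our random choices are independent in different parts of the key space, so later epochs know little about them. Third, Lemma~\ref{lem:typical} uses the randomness of $Q$ to limit how many stages one cell can serve. This is where the second factor $\log U$ in $\tau$ comes from.

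Section~\ref{sec:ub} proves the upper bound and can be read independently.

\section{The Input Construction}\label{sec:input}

\subsection{Parameters}

Assume the hypotheses of Proposition~\ref{prop:sel}. We write $o(1)$ for a quantity that tends to zero as $a_0$ grows; note that $\log n\ge a_0^2$. Set
\[
\gamma=100\lceil\log U\rceil,\quad B=2^\gamma,\quad L=\frac{\gamma}{10},\quad D=48\lceil\log a\rceil+1,\quad w=\left\lfloor\frac{\log n}{4\gamma r}\right\rfloor,\quad t=rw.
\]
Then $B\ge U^{100}\ge\log^{100}n$. Since $a^2r\le\tau$, we have $\log n/(4\gamma r)=\Omega(a^2\gamma)$. For large $a_0$ it follows that
\begin{equation}\label{eq:par}
w\ge a(D+3)\gamma,\qquad m/w\le8\gamma,\qquad B^{t+1}\le\sqrt n .
\end{equation}

\subsection{The Insertions}

The keys are the integers in $[0,B^{t+1})$. For $1\le i\le t+1$, divide this range into $N_i=B^{t+1-i}$ \emph{$i$-intervals} of length $B^i$. Divide the indices $1,\dots,t$ into $r$ \emph{windows} of $w$ consecutive indices, and let $i^*$ be the last index in the window of $i$.

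We define batches $1,\dots,t$ of insertions. Suppose $i$ is in window $\nu$. For every $i^*$-interval $I$, draw a set $X_{i,I}\subseteq[m]$ that contains each stage with probability $1/w$. All these choices are independent. Suppose that $s\in X_{i,I}$ and that $i$ is the first index of the window with this property. Then batch $i$ inserts the left endpoints of all $i$-intervals inside $I$ into each of the $a$ catalogs $(s,x,\nu)$. Batch $i$ has at most $maN_i$ items, so there are at most $n$ items in total.

\subsection{Handling Amortization}

The next lemma lets us treat both settings of the theorem together. It plays the role of the reduction from worst-case to amortized bounds in~\cite{Afs}. Since $mr\log a\le\log^2n$, we may assume that the query time $T$ is at most $\log^2n$.

\begin{lemma}\label{lem:epochs}
There is a random sequence of operations, divided into epochs $1,\dots,t$ and followed by a query $(Q,y)$, with the following properties.
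\begin{enumerate}
\item[(a)] Epoch $i$ begins by drawing the sets $X_{i,I}$, independently of the past, and inserting batch $i$. At the final query, the catalogs hold exactly batches $1,\dots,t$.
\item[(b)] The expected number of cells written in epoch $i$ is at most $B^{0.1}N_i$.
\item[(c)] $Q$ and $y$ are uniform and independent of each other and of the past. The expected cost of the final query is at most $T+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the incremental setting, insert the batches in order and note that $maU\le B^{0.1}$.

In the amortized setting, define $\mathrm{Run}(i)$ for $i\le t$ as follows. It draws fresh sets $X_{i,I}$ and inserts the batch determined by them and by the sets of the enclosing calls. It then calls $\mathrm{Run}(i+1)$ exactly $B$ times, and finally deletes its batch. $\mathrm{Run}(t+1)$ asks $R=2mat\lceil U\rceil$ independent uniform queries. In total, $\mathrm{Run}(1)$ makes at most $2matB^t$ updates and $RB^t$ queries. Its expected cost is therefore at most $R(T+1)B^t$.

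Choose one of the query positions uniformly in advance. The query at this position has expected cost at most $T+1$. Let epoch $i$ begin when the enclosing call of $\mathrm{Run}(i)$ begins, and let epoch $t$ end just before the query. By batch $i$ we mean the batch of this enclosing call. The call is uniform among $B^{i-1}$ disjoint calls, and it contains epoch $i$. So the expected cost of epoch $i$ is at most $R(T+1)N_i\le8U^6N_i\le B^{0.1}N_i$.
\end{proof}

For convenience, we add an epoch $t+1$ that belongs to no window. It writes a single new cell, which points to the root and becomes the root. Property (b) still holds.

Let $H_i$ be the history up to the end of epoch $i$, including the coins of the data structure. Let $M_i$ be the memory at that time. Let $W_j$ be the list of cells written in epoch $j$, with their pointers in $M_j$. Let $\last(c)$ be the last epoch in which cell $c$ is written, or $0$ if there is none.

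Write $X_i$ for the set $X_{i,I}$ with $y\in I$. An \emph{$i$-item} is an item of batch $i$ whose key is the left endpoint of the $i$-interval containing $y$. For a fixed history, each item of batch $i$ is an $i$-item with probability $1/N_i$.

If $i$ is the first index of window $\nu$ with $s\in X_i$, then the answer in catalog $(s,Q(s),\nu)$ is an $i$-item. Let $\cT$ be a smallest tree in $M_{t+1}$ that starts at the root and contains all answers. For each answer of the kind just described, choose a cell of $\cT$ holding it and call that cell an \emph{output of epoch $i$}.

\begin{ob}\label{ob:out}
Outputs whose epochs lie in one window belong to distinct stages. With probability at least $1/4$, there are at least $mr/2$ outputs.
\end{ob}
\begin{proof}
Each pair $(s,\nu)$ gives at most one output, and gives one with probability $1-(1-1/w)^w>5/8$. Apply Markov's inequality to the number of pairs that give none.
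\end{proof}

From now on we consider only outcomes with $|\cT|\le\log^2n$, since in the others the query already costs enough.

\section{Persistent Structures}\label{sec:pers}

\subsection{Recently Written Cells Are Scarce}

For $i<j$, let $\Gamma(j,i,\ell)$ be the set of cells that are the target of a pointer listed in $W_j$ and from which an $i$-item can be reached in at most $\ell$ steps in $M_i$. This set is determined by $(H_i,W_j,y)$.

\begin{lemma}\label{lem:scarce}
With probability $1-o(1)$, the following hold for all $1\le i<j\le t+1$ and all $\ell,z\le\log^2n$.
\begin{enumerate}
\item[(P1)] Among the cells that reach an $i$-item in at most $\ell$ steps in $M_{t+1}$, at most $2^\ell B^{1/2}$ have $\last\ge i$, and at most $2^\ell B^{-1/2}$ have $\last>i$.
\item[(P2)] $|\Gamma(j,i,\ell)|\le2^\ell$.
\item[(P3)] Suppose a tree of $z$ cells in $M_{t+1}$ contains an $i$-item and its root has $\last\ge i$. Then its items from queried catalogs belong to at most $(5z+\gamma)/\log a$ stages.
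\item[(P4)] $|X_i|\le48\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix the history. A cell reaches fewer than $2^{\ell+1}$ cells in $\ell$ steps, so it reaches an $i$-item with probability at most $2^{\ell+1}/N_i$ over $y$. By Lemma~\ref{lem:epochs}(b), the three quantities in (P1) and (P2) have expectations $O(2^\ell B^{0.1})$, $O(2^\ell B^{-0.9})$ and $O(2^\ell B^{-0.9})$. By Markov's inequality each bound fails with probability $O(B^{-0.4})$. There are only $O(\log^4n)$ choices of indices.

For (P3), fix the history and $y$ so that (P1) holds. Then $Q$ is still uniform. For given $i$ and $z$, there are at most $2^zB^{1/2}$ possible roots, $4^z$ trees for each root, and $2^z$ subsets of each tree. If a subset consists of items from $p$ distinct stages, these are all in queried catalogs with probability at most $a^{-p}$. So (P3) fails with probability at most $t\sum_{z\ge1}2^{4z}B^{1/2}2^{-5z-\gamma}=o(1)$.

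Finally, $|X_i|$ is binomial with mean at most $8\gamma$, by~\eqref{eq:par}. By the Chernoff bound it exceeds $48\gamma$ with probability at most $2^{-48\gamma}$.
\end{proof}

\subsection{Connectors}

Assume (P1)--(P4). An output of epoch $i$ has $\last\ge i$, because its item did not exist earlier. By (P1) with $\ell=0$, it has $\last=i$.

We process the outputs in nondecreasing order of epoch, and we \emph{stamp} cells of $\cT$ as we go. Consider an output of epoch $i$. If it is already stamped, do nothing. Otherwise walk upwards from it, giving each cell the stamp $i$, until the parent of the current cell is stamped or has $\last>i$. This happens eventually, since the root has $\last=t+1$. If the parent is stamped, the new path joins the connector of the parent. If not, the path starts a new \emph{connector}.

The connectors are disjoint subtrees of $\cT$ that contain all outputs. A cell with stamp $i$ has $\last\le i$, and hence an output of epoch $i$ has stamp $i$. Within a connector, stamps do not decrease downwards. A \emph{branch} is a maximal connected part of a connector with a single stamp. Every branch contains an output. A branch is \emph{large} if it has more than $L$ cells, and \emph{small} otherwise.

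Fix a connector. Let $z$ be its size and $i_0$ the stamp of its root. Let $g$ be the parent of its root in $\cT$, and let $j=\last(g)$. By construction, $j>i_0$.

\begin{lemma}\label{lem:root}
We have $z\ge\gamma/2$, and the root of the connector belongs to $\Gamma(j,i_0,z)$.
\end{lemma}
\begin{proof}
The walk that started the connector is a path from its root to an output of epoch $i_0$. Thus $g$ reaches an $i_0$-item in at most $z$ steps, and (P1) gives $1\le2^zB^{-1/2}$. No cell of the path is written after epoch $i_0$, so the path is present in $M_{i_0}$. The final pointers of $g$ are listed in $W_j$.
\end{proof}

The \emph{entry} of an output of epoch $i$ is its highest ancestor in its branch that has $\last=i$; this may be the output itself. An entry and its descendants in the branch form an \emph{entry tree}. Distinct entry trees are disjoint. We \emph{discard} an output if its epoch lies in the window of $i_0$ or of $j$, or if its entry tree has more than $L$ cells. The other outputs are \emph{kept}.

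\begin{lemma}\label{lem:discard}
At most $31z/\log a$ outputs of the connector are discarded.
\end{lemma}
\begin{proof}
Apply (P3) to the connector together with $g$. By Observation~\ref{ob:out}, any one window contributes at most $(5z+5+\gamma)/\log a\le8z/\log a$ outputs. Again by (P3), an entry tree with $z'>L=\gamma/10$ cells has at most $15z'/\log a$ outputs. Sum over the two windows and over the disjoint entry trees.
\end{proof}

\section{The Lower Bound Proof}\label{sec:lb}

It remains to bound the number of kept outputs. To locate the root of a connector we need $W_j$. We therefore study, for each fixed $j\le t+1$, an observer who knows $W_j$ and $y$ from the start and then sees the history one epoch at a time.

\subsection{Definitions}

\begin{definition}
Let $i\le t$. A cell is \emph{$i$-near} if it reaches an $i$-item in at most $L$ steps in $M_i$. It is \emph{$i$-active} if it is $i$-near and is written in epoch $i$. It is \emph{likely $i$-near}, or \emph{likely $i$-active}, if the respective event has probability at least $B^{-D}$ given $(H_{i-1},W_j,y)$. Let $\theta_j(c)$ be the least $i$ such that $c$ is $i$-near or likely $i$-near, or $\infty$ if there is none.
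\end{definition}

Whether $\theta_j(c)\le i$ is determined by $(H_i,W_j,y)$.

\begin{lemma}\label{lem:freeze}
With probability $1-o(1)$,
\begin{enumerate}
\item[(P5)] $\last(c)\le\theta_j(c)+D$ for all cells $c$ and all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i$, $j$ and the whole history. Whether a cell is $i$-near depends on $y$ only through its $i$-interval. In any memory, a cell is $i$-near for at most $2^{L+1}=2B^{0.1}$ intervals. Taking conditional expectations, it is likely $i$-near for at most $2B^{D+0.1}$ intervals. The expected number of cells written after epoch $i+D$ is at most $2B^{0.1}N_iB^{-D-1}$. Hence one of them is $i$-near or likely $i$-near with probability $O(B^{-0.8})$. Take a union bound over $i$ and $j$.
\end{proof}

\begin{definition}
Epoch $i$ is \emph{unbiased} for $j$ if the value taken by $X_i$ has conditional probability, given $(H_{i-1},W_j,y)$, at most twice its unconditional probability.
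\end{definition}

\begin{lemma}\label{lem:unbiased}
With probability $1-o(1)$,
\begin{enumerate}
\item[(P6)] for all $j$, every epoch $i\le t$ outside the window of $j$ is unbiased for $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $j<i$, then $H_{i-1}$ determines $W_j$ and there is nothing to prove. Otherwise $j>i^*$. The list $W_j$ has a prefix-free encoding with $O(\log^2n)$ bits per written cell. Its entropy is therefore $O(B^{0.1}N_j\log^2n)$, which is at most $B^{-0.8}N_{i^*}$. The $N_{i^*}$ sets $X_{i,I}$ are independent of each other and of $H_{i-1}$. So their mutual informations with $W_j$ satisfy
\[
\sum_I\mathbf I(X_{i,I};W_j\mid H_{i-1})\le B^{-0.8}N_{i^*}.
\]
The key $y$ selects a uniform $I$. By Pinsker's inequality, the expected total variation distance between the conditional and unconditional laws of $X_i$ is at most $B^{-0.4}$. The values whose probability more than doubles have conditional mass at most twice that distance. So epoch $i$ is biased with probability at most $2B^{-0.4}$. Take a union bound over $i$ and $j$.
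\end{proof}

\subsection{Answers Are Hard to Predict}

\begin{definition}
Fix $i$ and $j$. A \emph{probe} is a likely $i$-active cell together with a sequence of at most $L$ pointer choices. A list of $p$ probes \emph{succeeds} if epoch $i$ is unbiased for $j$ and, in $M_i$, the probes end at items of queried catalogs from $p$ distinct stages, all of which belong to $X_i$.

Let $\lambda=a/11$. We call $Q$ \emph{typical} for $(i,j)$ if, for every $p\ge1$, every list of $p$ probes succeeds with probability at most $\lambda^{-p}$ given $(H_{i-1},W_j,y,Q)$.
\end{definition}

Typicality is determined by $(H_{i-1},W_j,y,Q)$. It must cover all lists at once, because a query may choose its list using $Q$. We obtain a tail bound strong enough for this by analyzing independent repetitions, in the spirit of~\cite{IK}.

\begin{lemma}\label{lem:typical}
With probability $1-o(1)$,
\begin{enumerate}
\item[(P7)] $Q$ is typical for all $(i,j)$.
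\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i$ and $j$. The expected number of $i$-active cells is at most $B^{0.1}N_i\cdot2^{L+1}/N_i=2B^{0.2}$. So the expected number of likely $i$-active cells is at most $2B^{D+0.2}$. Except with probability $2B^{-0.8}$, there are at most $B^{D+1}$ of them, and hence at most $B^{D+2}$ probes. Fix a value of $(H_{i-1},W_j,y)$ for which this holds.

Consider a list of $p$ probes, and let $f(Q)$ be its conditional probability of success. Put $h=(D+3)\gamma$. Sample $h$ independent copies of epoch $i$ from its conditional distribution, and one independent uniform $Q$. The list succeeds in all copies with probability $\E_Q[f(Q)^h]$.

Condition on the outcomes of some initial copies and on success in all of them. This fixes $Q$ on a set $Z$ of at most $hp$ stages and leaves it uniform elsewhere. The outcome of the next copy determines the $p$ items at which the probes end. For success, they must come from distinct stages in $X_i$, and at least $p-|X_i\cap Z|$ of these stages lie outside $Z$. The items are then in queried catalogs with probability at most $a^{|X_i\cap Z|-p}$. Success also requires an unbiased outcome, so we may average over the unconditional law of $X_i$ at the cost of a factor of two. The next copy thus succeeds with probability at most
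\[
2a^{-p}(1+a/w)^{hp}\le(2e/a)^p,
\]
where we used $w\ge ah$ from~\eqref{eq:par}.

It follows that $\E_Q[f(Q)^h]\le(2e/a)^{ph}$. Since $4e<11$, Markov's inequality gives
\[
\Pr_Q[f(Q)>\lambda^{-p}]\le2^{-ph}=B^{-(D+3)p}.
\]
Summing over the at most $B^{(D+2)p}$ lists, and then over $p$, gives at most $2/B$. Take a union bound over $i$ and $j$.
\end{proof}

\subsection{Describing and Replaying a Connector}

A \emph{description} of size $z$, where $\gamma/2\le z\le\log^2n$, consists of the following data.
\begin{itemize}
\item Two epochs $i_0<j$ and an index in $[2^z]$.
\item A rooted binary tree with $z$ nodes, whose edges specify pointer choices. It is partitioned into connected branches, which are called large or small as before.
\item Some nodes outside the top branch marked as kept outputs, and some nodes marked as entries. Each kept output has exactly one entry among its ancestors in its branch (itself included), at distance at most $L$.
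\item For each large branch other than the top one, an epoch in $[t]$.
\item For each small branch other than the top one, a marked node called its \emph{sentinel}, and an \emph{offset} in $\{0,\dots,D\}$.
\end{itemize}
There are $(t+1)^2\le2^z$ choices for the two epochs, $2^z$ for the index, $4^z$ for the tree, $16^z$ for the partition and the marks, and $t^{z/L}\le2^z$ for the epochs of large branches. So the number of descriptions of size $z$ with at most $b$ branches is at most
\begin{equation}\label{eq:count}
2^{9z}(D+1)^b.
\end{equation}

\subparagraph{The replay.}
A description defines a process that runs alongside the epochs. We write $\theta$ for $\theta_j$. A branch is first waiting, then \emph{open}, and then \emph{closed}. An open branch has a cell assigned to its top node. When a branch closes at the end of epoch $i$, we follow pointers from this cell in $M_i$ to assign cells to the top nodes of its child branches, and these become open.

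An open small branch also has a \emph{cursor}, which is a node together with a cell. The cursor starts at the top node. At the end of epoch $i$ we perform the following steps.
\begin{enumerate}
\item If $i=i_0$, use the index to pick a cell from $\Gamma(j,i_0,z)$, listed in a fixed order. Assign it to the root and close the top branch. If there is no such cell, no branch ever closes.
\item Consider the branches that were open at the start of epoch $i$. A large one closes if its given epoch is $i$. A small one with offset $d$ closes if its cursor is at the sentinel and the cursor's cell $c$ satisfies $\theta(c)+d=i$.
\item Consider each small branch that is now open. While its cursor is not at the sentinel and the cursor's cell $c$ satisfies $\theta(c)+D\le i$, move the cursor one step towards the sentinel, following the corresponding pointer of $c$ in $M_i$.
\end{enumerate}
The state after epoch $i$ is determined by $(H_i,W_j,y)$. Let $p_i$ be the number of kept outputs in the branches that close in epoch $i$.

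\subparagraph{Predictions and surprises.}
At the start of epoch $i$, call an open branch \emph{scheduled} in either of two cases:
\begin{itemize}
\item it is large and its given epoch is $i$;
\item it is small, its cursor is at the sentinel with a cell $c$ satisfying $\theta(c)+d=i$, and either $d\ge1$ or $c$ is likely $i$-near.
\end{itemize}
This is determined by $(H_{i-1},W_j,y)$. Indeed, if $d\ge1$ then the condition concerns an earlier epoch. If $d=0$ and $c$ is likely $i$-near, it says only that $\theta(c)>i-1$. Every scheduled branch closes in epoch $i$.

For each kept output of a scheduled branch, follow pointers in $M_{i-1}$ from the top cell of the branch to the position of the entry. Pair the cell reached with the pointer choices that lead from the entry to the output. Let $\Lambda_i$ be the list of these pairs. It is also determined by $(H_{i-1},W_j,y)$.

A \emph{surprise} occurs in epoch $i$ if a cell held by a cursor at the start of the epoch is $i$-near but not likely $i$-near, or if a cell of $\Lambda_i$ is $i$-active but not likely $i$-active. At most $2z$ cells are involved, and they are known before the epoch. Since $Q$ is independent of the history and $y$,
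\begin{equation}\label{eq:surprise}
\Pr[\text{surprise in epoch }i\mid H_{i-1},W_j,y,Q]\le2zB^{-D}.
\end{equation}

Call epoch $i$ \emph{consistent} if at least one of the following holds:
\begin{enumerate}
\item[(a)] $p_i=0$;
\item[(b)] $p_i\le48\gamma$ and a surprise occurs;
\item[(c)] $Q$ is typical for $(i,j)$, and $\Lambda_i$ is a list of exactly $p_i$ probes that succeeds.
\end{enumerate}
A description is \emph{realized} if all its branches close and all epochs $1,\dots,t$ are consistent.

\begin{lemma}\label{lem:real}
If (P1)--(P7) hold, every connector has a realized description with the same size, branches and kept outputs.
\end{lemma}
\begin{proof}
Take the values $i_0$ and $j$ of the connector, and the index of its root in $\Gamma(j,i_0,z)$. This index exists and is at most $2^z$, by Lemma~\ref{lem:root} and (P2). Copy the shape, the branches, the kept outputs and their entries. Give each large branch its stamp as its epoch.

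Consider a small branch with stamp $i$, other than the top branch. Choose a path from its top cell to one of its outputs. All cells of this path are $i$-near, so they have $\theta\le i$. The output has $\last=i$, so it has $\theta+D\ge i$ by (P5). Let the sentinel be the first cell $c$ of the path with $\theta(c)+D\ge i$, and let the offset be $i-\theta(c)\in\{0,\dots,D\}$.

We claim that the replay assigns the correct cells and closes each branch in the epoch given by its stamp. This is true for the top branch. A branch that closes at its stamp is never written again, so its children receive the correct top cells. Their stamps are strictly larger. A large child then closes on time by definition. In a small child with stamp $i$, property (P5) ensures that the cursor follows only final pointers. Every cell before the sentinel has $\theta+D\le i-1$, so the cursor arrives by the end of epoch $i-1$. The offset then makes the branch close in epoch $i$. The claim follows by induction.

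It remains to check consistency of an epoch $i$ with $p_i>0$. Outputs of epoch $i$ belong to distinct stages in $X_i$, so $p_i\le48\gamma$ by (P4). If there is a surprise, (b) holds. Suppose there is none. Since some output of epoch $i$ is kept, $i\ne i_0$ and $i$ is outside the window of $j$. An unscheduled branch could close only if its offset were zero and its sentinel were $i$-near without being likely $i$-near, which is a surprise. So all closing branches are scheduled, and $|\Lambda_i|=p_i$.

In such a branch, the cells strictly above an entry have $\last<i$. Hence the cells of $\Lambda_i$ are the true entries. They are $i$-active, and so they are likely $i$-active because there is no surprise. Thus $\Lambda_i$ consists of probes, and in $M_i$ they end at the kept outputs. By (P6) the list succeeds, and by (P7) case (c) holds.
\end{proof}

\subsection{A Potential Function Argument}

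\begin{lemma}\label{lem:pot}
A fixed description with $p$ kept outputs is realized with probability at most $e\lambda^{-p}$.
\end{lemma}
\begin{proof}
Let $Y_i=\lambda^{p_i}$ if epoch $i$ is consistent, and $Y_i=0$ otherwise. The potential $\Phi_i=Y_1\cdots Y_i$ is determined by $(H_i,W_j,y,Q)$. We bound the expectation of $Y_i$ given $(H_{i-1},W_j,y,Q)$.

By~\eqref{eq:surprise} and the choice of $D$, case (b) contributes at most $a^{48\gamma}\cdot2zB^{-D}\le2z/B\le1/t$. If $\Lambda_i$ is empty, then cases (a) and (c) both force $p_i=0$, and together they contribute at most $1$. If $\Lambda_i$ is not empty, then case (a) is impossible, and by typicality case (c) contributes at most $\lambda^{|\Lambda_i|}\lambda^{-|\Lambda_i|}=1$.

Hence $\E[\Phi_t]\le(1+1/t)^t\le e$. If the description is realized, then $\Phi_t=\lambda^p$. Apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sel}]
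Call a description of size $z$ \emph{dense} if it has $p\ge20z/\log a$ kept outputs and at most $2p$ branches. For large $a_0$ we have $\lambda/(D+1)^2\ge\sqrt a$. By~\eqref{eq:count} and Lemma~\ref{lem:pot}, some dense description is realized with probability at most
\[
\sum_{z\ge\gamma/2}\ \sum_{20z/\log a\le p\le z}e\,2^{9z}a^{-p/2}\le\sum_{z\ge\gamma/2}e\,z\,2^{-z}=o(1).
\]
By Observation~\ref{ob:out}, with probability at least $1/5$ the following all hold: there are at least $mr/2$ outputs, (P1)--(P7) hold, and no dense description is realized.

Take such an outcome with $|\cT|\le\log^2n$, and a connector of size $z$. If more than half of its outputs are discarded, it has at most $62z/\log a$ outputs by Lemma~\ref{lem:discard}. Otherwise, let $p$ outputs be kept. The connector then has at most $2p$ outputs, and hence at most $2p$ branches. Its description from Lemma~\ref{lem:real} is realized, so it is not dense, and $2p<40z/\log a$.

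In both cases the connector has at most $62z/\log a$ outputs. The connectors are disjoint and do not contain the added root, so the query costs at least $mr\log a/124$. By Lemma~\ref{lem:epochs}(c), $T=\Omega(mr\log a)$.
\end{proof}

\section{The Matching Upper Bound}\label{sec:ub}

We assume $\log n\le U\le2^{\sqrt{\log n}}$, so that $\tau\ge1$, and we achieve update time $U^{O(1)}$. This suffices for Theorem~\ref{thm:main}(ii). Indeed, we can run the construction with $U'=\min\{U^{1/c_0},2^{\sqrt{\log n}}\}$ for a large integer $c_0$, and the definition of the growth index gives $A(G,n,U')\le c_0^2A(G,n,U)$. We also assume that $G$ is connected, and we make keys distinct by breaking ties. Put $u=\lceil\log U\rceil$ and $\eta=\log n/\log U$.

We group the catalogs into overlapping blocks of $O(\eta)$ catalogs, so that any query of size $\log n$ is covered by $O(A^2u)$ blocks. This resembles blocking with replication in external memory~\cite{NGV}. Inside a block we perform the searches of van Emde Boas~\cite{vEB} for all wanted catalogs together. Joint predecessor searches were also used by Chan and Nekrich~\cite{CN} for point location.

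\subsection{Shrinking the Catalog Graph}

\begin{lemma}\label{lem:shrink}
There are a graph $G^*$ of degree at most $\Delta$ with $O(n\log n)$ nodes, and a map $\varphi$ from the vertices of $G$ to the nodes of $G^*$, with the following properties. Each node has $O(\tau)$ preimages. Given a connected set $K$ with $|K|\le\log n$, we can find in $O(\log n)$ time a subtree of $G^*$ that contains $\varphi(K)$ and has $O(\min\{\log n,A^2u^2\})$ nodes.
\end{lemma}
\begin{proof}
If $A^2\ge\tau/(10\Delta)$, then $\log n=O(A^2u^2)$ and we take $G^*=G$. Otherwise let $\rho=\lfloor\tau/(10\Delta A)\rfloor\ge A$ and $\mu=A\log n/\rho$. Then $\mu\le\log n$ and $\mu=O(A^2u^2)$.

Apply Lemma~\ref{lem:part} to a spanning tree of $G$, and call the parts \emph{clusters}. If there is only one cluster, let $G^*$ be a single node. Otherwise contract the clusters to obtain a simple graph $G_1$. Call a cluster \emph{close} if, in $G_1$, it is within distance $7$ of a cluster meeting $K$. The vertices of a close cluster are within distance $8\Delta\rho\le\tau/A$ of $K$. By the definition of $A$, there are at most $\mu$ close clusters. It remains to reduce the degrees of $G_1$ while losing only a constant factor.

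Repeatedly choose an unassigned cluster $c$ whose degree $\deg(c)$ in $G_1$ is largest. Make it a \emph{center}, and assign to it the set $S(c)$ of all unassigned clusters within distance two of it. Centers are at distance at least three from each other, so their neighborhoods in $G_1$ are disjoint. Identify each $S(c)$ to a single vertex $c$, obtaining a simple graph $G_2$. The degree $d(c)$ of $c$ in $G_2$ is at most $|S(c)|\deg(c)$, so $\log(1+d(c))\le|S(c)|+\deg(c)$.

Let $K_2$ be the image of $K$ in $G_2$. It is connected. For $c\in K_2$, the clusters of $S(c)$, the neighbors of $c$ in $G_1$, and the centers adjacent to $c$ in $G_2$ are all close. Writing $\sim$ for adjacency in $G_2$, we get
\begin{equation}\label{eq:sums}
\sum_{c\in K_2}\bigl(|S(c)|+\log(1+d(c))\bigr)\le3\mu,\qquad
\sum_{c\in K_2}\sum_{c'\sim c}\frac1{d(c')}\le\mu .
\end{equation}
The second inequality holds because each $c'$ contributes at most one in total.

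Give an edge $f=\{c,c'\}$ of $G_2$ the length $\ell_f=\lceil\log\min\{d(c),d(c')\}\rceil$, and let
\[
Z_c=\sum_{f\ni c}2^{-\ell_f}\le1+\sum_{c'\sim c}\frac1{d(c')}.
\]
To build $G^*$, replace $c$ by a path of $|S(c)|+\lceil Z_c\rceil$ nodes, called its \emph{spine}. The first $|S(c)|$ nodes represent the clusters of $S(c)$, and this defines $\varphi$. From each other node hang a binary tree. By Kraft's inequality, these trees can be chosen to have a separate leaf of depth $\ell_f$ for each edge $f\ni c$; we keep only the ancestors of these leaves. Finally, join the two leaves that belong to each edge. The resulting graph has degree at most three and $O(n\log n)$ nodes.

Given $K$, a traversal of $K$ yields a rooted spanning tree of $K_2$. Take the spines of $K_2$. For each edge $f$ of the spanning tree, take the path through its two leaves that joins the two spines. This path has $O(1+\ell_f)=O(1+\log d(c))$ nodes, where $c$ is the child endpoint of $f$. By~\eqref{eq:sums}, the total size is $O(\mu)$. With static pointers from the edges of $G$ to their leaves, the time is $O(|K|+\mu)$.
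\end{proof}

A \emph{block} is any rooted subtree of $G^*$ with at most $\Delta u$ nodes. Its catalogs are those that $\varphi$ maps into it, so there are $O(\tau u)=O(\eta)$ of them. We number them in the order of a fixed traversal of the block. A set of catalogs of a block is stored as a bit mask in $O(1)$ words. Two blocks are \emph{adjacent} if an edge of $G^*$ joins them. Each node lies in $2^{O(u)}$ blocks, so each block has at most $\delta=U^{O(1)}$ adjacent blocks. At each node we keep a trie of the traversals of the blocks rooted there. It finds the record of a given block in $O(u)$ time.

\subsection{Moving Between Blocks}

Each block $\beta$ has a sorted list $\cL_\beta$. It contains $-\infty$, the keys inserted into the catalogs of $\beta$, and some keys copied from other lists. A deletion only marks an item as dead and leaves its key in the lists. After every $n$ updates we rebuild everything by reinserting the live items. Hence each list has $O(n)$ elements.

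\begin{lemma}\label{lem:bridge}
The lists can be maintained with amortized $U^{O(1)}$ time and $U^{O(1)}$ list insertions per update, so that the following holds. From the predecessor of $y$ in $\cL_\beta$, we can find its predecessor in the list of any adjacent block in $O(u)$ time.
\end{lemma}
\begin{proof}
We use the bridges of~\cite{CG,MN}. For each pair of adjacent blocks, some keys that occur in both lists are \emph{bridges}, including $-\infty$. The elements of the two lists between consecutive bridges, or after the last bridge, form a \emph{gap}. We keep every gap of size at most $8\delta$. A gap has a search tree for each of the two lists, which includes its left bridge. Every list element has a search tree over the adjacent blocks, which gives for each of them the gap that the element lies in or begins. Two searches, in $O(\log\delta)=O(u)$ time, then cross from one block to the next.

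When a gap has size $g>8\delta$, we cut it into gaps of size at most $4\delta$ using at most $g/(4\delta)$ new bridges. Each new bridge is copied to the other list if necessary. Consider the potential $\sum\max\{0,\text{size}-4\delta\}$, summed over all gaps. A list insertion raises it by at most $\delta$. Cutting a gap lowers it by at least $g/2$, and the copies raise it by at most $g/4$. The net decrease pays for the $O(g\log n)$ work. It also shows that there are no more copies than direct list insertions. An update makes $U^{O(1)}$ direct insertions.
\end{proof}

\subsection{Searching Inside a Block}

\begin{lemma}\label{lem:block}
A block $\beta$ can be maintained in amortized $U^{O(1)}$ time per list insertion or catalog update, so that the following holds. Given the predecessor of $y$ in $\cL_\beta$ and the mask of $q\ge1$ wanted catalogs, we can find their answers in $O(q\log(2+\eta/q))$ time.
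\end{lemma}
\begin{proof}
Store $\cL_\beta$ at the leaves of a weight-balanced B-tree~\cite{AV} with branching parameter $U_0=\lceil U\rceil$. This tree has height $O(\eta)$ and degree $O(U_0)$. A node of height $h$ has $O(U_0^h)$ leaves below it, and it splits only after $\Omega(U_0^h)$ insertions below it.

A node $x$ stores the mask $P(x)$ of the catalogs of $\beta$ that have a live key below $x$. If $x$ is not the root, let $F(x)=P(\mathrm{parent}(x))\setminus P(x)$. For each catalog in $F(x)$, the node stores the last live item of that catalog to the left of $x$, if there is one. These records are the leaves of a balanced binary tree, whose nodes carry the masks of the catalogs below them. Each leaf of the B-tree also has a balanced binary tree over the sequence of its ancestors.

\emph{Queries.} Let $x_0$ be the leaf holding the predecessor of $y$, and let $x_1,x_2,\dots$ be its ancestors. A catalog in $P(x_0)$ has its answer at $x_0$. Any other nonempty catalog lies in $F(x_h)$ for exactly one $h$. It has no live key below $x_h$, and none between $x_0$ and $y$. So its record at $x_h$ is its answer.

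The intersection of $P(x_h)$ with the wanted mask grows with $h$, and it changes at most $q$ times. We find all the changes by bisection, entering only those ranges of $h$ whose two ends give different intersections. In a balanced binary tree with $s$ leaves, the paths to $q$ leaves contain $O(q\log(2+s/q))$ nodes. So the bisection takes $O(q\log(2+\eta/q))$ time.

If $F(x_h)$ contains $q_h\ge1$ wanted catalogs, the masks guide us to their records in time $O(q_h\log(2+|F(x_h)|/q_h))$. The sets $F(x_h)$ are disjoint, so their sizes sum to $O(\eta)$. By concavity, the total time is again $O(q\log(2+\eta/q))$.

\emph{Updates.} We keep an ordinary search tree for each catalog. With it, the data of any one node can be recomputed in $U^{O(1)}$ time. Suppose a key $\kappa$ is inserted into or deleted from catalog $v$, and let $\kappa'$ be the next live key of $v$, if any. The masks $P$ change only at ancestors of $\kappa$, and the sets $F$ change only at their children. An existing record of $v$ changes only at a node $x$ that lies between $\kappa$ and $\kappa'$ and has $v\in F(x)$. The parent of such a node contains a live key of $v$, so it is an ancestor of $\kappa$ or of $\kappa'$. It therefore suffices to recompute the $O(U\eta)$ nodes on two root-to-leaf paths and among their children. A copied key is inserted in the same way, without changing any mask.

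When a node of height $h$ splits, we recompute all data in the subtree of its parent, including the ancestor trees of the leaves. This takes $U_0^h\cdot U^{O(1)}$ time, which is $U^{O(1)}$ amortized for each of the $O(\eta)$ levels.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Each catalog belongs to $U^{O(1)}$ blocks. By Lemmas~\ref{lem:bridge} and~\ref{lem:block}, the amortized update time is $U^{O(1)}$, including the periodic rebuilding.

Consider first a query $K$ with $k\le\log n$ vertices. Compute the subtree of Lemma~\ref{lem:shrink} and partition it into $b$ blocks, using Lemma~\ref{lem:part} with parameter $u$. Then $bu=O(\log n)$ and $b=O(A^2u)$, so $b\eta=O(A^2\log n)$. Let $k_\beta$ be the number of vertices of $K$ mapped into block $\beta$. Traversing the blocks gives their records and their wanted masks in $O(bu+k)=O(\log n)$ time.

We locate $y$ in one list by an ordinary tree search. The $b$ blocks are connected under adjacency, so Lemma~\ref{lem:bridge} locates $y$ in all the other lists in $O(bu)=O(\log n)$ time. By Lemma~\ref{lem:block} and concavity, the remaining time is of order
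\[
\sum_{\beta:\,k_\beta>0}k_\beta\log\left(2+\frac\eta{k_\beta}\right)\le k\log\left(2+\frac{b\eta}k\right)
=O\left(k\log A+k\log\left(2+\frac{\log n}k\right)\right).
\]
This is $O(k\log A+\log n)$.

If $k>\log n$, use Lemma~\ref{lem:part} to split the query into $O(k/\log n)$ connected sets of at most $\log n$ vertices. Answering them separately takes $O(k\log A)$ time.
\end{proof}

\end{document}
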